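\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Cdb}{\mathbb C}
\newcommand{\Rdb}{\mathbb R}
\newcommand{\Tdb}{\mathbb T}
\newcommand{\Zdb}{\mathbb Z}
\newcommand{\Ndb}{\mathbb N}
\newcommand{\Edb}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\tM}{\widetilde M}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Antilinear symmetries of injective factors]{Antilinear symmetries of injective factors, and injective real factors}
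\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to cocycle conjugacy, the actions of a countable amenable group on an injective factor in which the group elements may act conjugate linearly (equivalently, by antiautomorphisms). Every type other than I is covered, and we determine the range of the invariant. It follows that injective real factors of type III, including those of type III$_0$, are classified by the flow of weights together with a commuting involution, and that for each $n$ some injective factor has exactly $n$ real forms. We also classify amenable group actions on injective real factors, and amenable groups of outer symmetries of the hyperfinite II$_1$ factor.
\end{abstract}

\maketitle

\section{Introduction}

A symmetry of a quantum system may be unitary or antiunitary. On a factor of observables it is therefore a $*$-automorphism which is either linear or conjugate linear. The second kind includes time reversal, and the conjugation on the complexification of a real von Neumann algebra. Composing with the adjoint turns the maps of the second kind into antiautomorphisms. For \emph{linear} actions of countable amenable groups on injective factors there is a complete theory, due to Connes, Jones, Ocneanu, Sutherland, Takesaki, Kawahigashi and Katayama \cite{Co1,J1,Oc,ST1,KwST,KaST}. Masuda gave a proof which does not depend on the type \cite{Ma}.

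Less is known when conjugate linear maps are allowed. For the group of order two one is asking for the real forms of a factor (cf.\ \cite[Problem 1.6]{Ros}). The hyperfinite II$_1$ factor $\cR$ has only one, by St{\o}rmer \cite{Sto} and Giordano and Jones \cite{GJ}. The injective factors of types II$_\infty$ and III$_1$ also have one, and those of type III$_\lambda$, $0<\lambda<1$, have two \cite{Gi1,Gi2,Sta}. For work on type III$_0$ see \cite{Gi2,ARU,Us}; we know of no complete classification in that case. Rakhimov and Usmanov studied outer conjugacy of a single automorphism or antiautomorphism \cite{RU}. For groups acting on an injective real factor, Rakhimov treated finite groups and free actions of amenable groups in type II$_1$ \cite{Ra1,Ra3}, and amenable groups in type III$_\lambda$, $\lambda\ne1$ \cite{Ra2}. After complexification these are actions of a direct product $H\times\Zdb_2$. To our knowledge the general problem has remained open. Here the factor has arbitrary type, and the conjugate linear elements of the group need not include a central element, or even an involution.

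We solve this problem. Section \ref{main} defines the invariant and states the main result, Theorem \ref{class}: the invariant is complete, and all of its values occur. The applications to real factors come next, in Section \ref{real}, since they need only that statement. Section \ref{coh} proves two cohomology vanishing results in the central sequence algebra. The point there is that a conjugate linear symmetry always interchanges a suitable projection with its complement, so that cocycles can be induced from the subgroup which acts linearly. Section \ref{uniq} proves that the invariant is complete, and Section \ref{mod} constructs the models. Section \ref{outer} classifies amenable groups of outer symmetries of $\cR$ by a twisted third cohomology class.

Several ideas are borrowed. From Masuda \cite{Ma} we take the plan of moving the discrepancy between two actions into the central sequence algebra, using continuity of the canonical extension, and removing it there by Ocneanu's theorem. In place of his intertwining argument we use a free presentation of the group and Effros' argument for open orbits \cite{Ef}. We do not assume the linear classification, which is a special case. Our models adapt those in \cite{J1,ST1,KwST}. For the group of order two, the uniqueness statement is close to Giordano's conjugacy results for antiautomorphisms of McDuff factors \cite{Gi1}.

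The rest of this section fixes conventions. Von Neumann algebras have separable predual, except for central sequence algebras and their subalgebras. A \emph{symmetry} is a $*$-automorphism which is linear or conjugate linear, and its \emph{sign} is $1$ or $-1$ accordingly. The symmetries of $M$ form a Polish group $\Sym(M)$, in which $\Aut(M)$ with the $u$-topology is an open subgroup. We write $\overline{\Int}(M)$ for the closure of the inner automorphisms. Bounded sets, and in particular the unitary group $U(M)$, carry the strong* topology.

Let $G$ be a countable group, $\eps:G\to\{\pm1\}$ a homomorphism, and $G_+=\ker\eps$. An \emph{$\eps$-action} is a homomorphism $\alpha:G\to\Sym(M)$ such that $\alpha_g$ has sign $\eps(g)$. An \emph{$\alpha$-cocycle} is a map $w:G\to U(M)$ with $w_{gh}=w_g\alpha_g(w_h)$, and then $\Ad w_g\circ\alpha_g$ is a \emph{cocycle perturbation} of $\alpha$. We say that $\beta$ is \emph{cocycle conjugate} to $\alpha$ if it is a cocycle perturbation of $\sigma\alpha\sigma^{-1}$ for some $\sigma\in\Aut(M)$.

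The \emph{core} of a factor $M$ is denoted by $(\tM,\theta,\tau)$; see \cite{CT,FT,Tak}. Thus $\theta$ is a flow on $\tM$ with fixed point algebra $M$, and $\tau$ is a trace with $\tau\circ\theta_t=e^{-t}\tau$. The restriction of $\theta$ to the center $C=Z(\tM)$ is the \emph{flow of weights}. Conversely, a von Neumann algebra with a faithful normal semifinite trace, and a continuous flow scaling it in this way, is the core of its fixed point algebra (\cite[Section III.5]{CT}, \cite[Chapter XII]{Tak}).

Every $\alpha\in\Sym(M)$ has a unique extension $\tilde\alpha\in\Sym(\tM)$ which commutes with $\theta$ and preserves $\tau$. For linear $\alpha$ this is the canonical extension of \cite{HS}. A conjugate linear $\alpha$ is an isomorphism onto the conjugate algebra, whose core is the conjugate of $\tM$, so the same construction applies. For uniqueness, note that such an extension must send the density $h_\varphi$ of the dual weight of a faithful normal state $\varphi$ to $h_{\varphi\circ\alpha^{-1}}$. The homomorphism $\alpha\mapsto\tilde\alpha$ is continuous, since it is well known to be so on $\Aut(M)$.

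We fix a free ultrafilter $\omega$ on $\Ndb$. The central sequence algebra $M_\omega$ consists of the bounded sequences with $\lim_\omega\|[a_k,\varphi]\|=0$ for $\varphi\in M_*$, modulo those which tend to $0$ strong* along $\omega$. Its projections and unitaries lift to sequences of the same kind \cite{Co1}. If $\alpha^k$ converges in $\Sym(M)$ then $(a_k)\mapsto(\alpha^k(a_k))$ is a symmetry of $M_\omega$, which we say is \emph{induced} by $(\alpha^k)$. In particular $\Sym(M)$ acts on $M_\omega$, and the automorphisms which act trivially are called \emph{centrally trivial}. We will use the following deep facts.

\begin{theorem}\label{known}
Let $M$ be an injective factor, not of type {\rm I}, and let $\sigma\in\Aut(M)$.
\begin{enumerate}
\item $\sigma\in\overline{\Int}(M)$ if and only if $\tilde\sigma$ is the identity on $C$.
\item $\sigma$ is centrally trivial if and only if $\tilde\sigma$ is inner.
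\item $M$ is McDuff. If $M$ is infinite, then every isomorphism of its flow of weights with that of another such factor is induced by an isomorphism of the factors.
\end{enumerate}
\end{theorem}

For (1) and (2) see \cite{Co1,Co2} and \cite[Theorem 1]{KwST}; they are quoted in this form in \cite[Section 4]{Ma}. For (3) see \cite{Co2,Kr,Ha,ST2}. We also record two elementary facts about conjugations.

\begin{lemma}\label{elem}
Let $\kappa$ be a conjugate linear symmetry of any von Neumann algebra $B$, with $\kappa^2=\id$.
\begin{enumerate}
\item If $a\in U(B)$ and $a\kappa(a)=1$, then $a=v\kappa(v^*)$ for some $v\in U(B)$.
\item If $B$ has no nonzero abelian projections, then $\kappa(e)=1-e$ for some projection $e\in B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The normal linear antiautomorphism $x\mapsto\kappa(x^*)$ fixes $a$, hence every element of the commutative von Neumann algebra generated by $a$. Let $v$ be a unitary square root of $a$ in that algebra.

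(2) Let $e$ be a maximal projection with $e\kappa(e)=0$, and put $p=1-e-\kappa(e)$. If $h\in pBp$ is selfadjoint and $y=h-\kappa(h)$, then $\kappa(y)=-y$. So $\kappa$ interchanges the supports of $y_+$ and $y_-$. The support of $y_+$ could be added to $e$, so $y=0$ by maximality. Thus $\kappa(x)=x^*$ on $pBp$. Since $\kappa$ is multiplicative, $pBp$ is commutative, and $p=0$.
\end{proof}

\section{The classification theorem}\label{main}

Let $\alpha$ be an $\eps$-action of $G$ on a factor $M$. Put
$$N(\alpha)=\{g\in G:\tilde\alpha_g\text{ is inner}\},\qquad
E(\alpha)=\{(u,n)\in U(\tM)\times N(\alpha):\tilde\alpha_n=\Ad u\}.$$
Then $N(\alpha)$ is a normal subgroup of $G$ contained in $G_+$, and $E(\alpha)$ is a central extension of it by $U(C)$. The group $G\times\Rdb$ acts on $C$ and on $E(\alpha)$ by
$$\rho_{(g,t)}(z)=\tilde\alpha_g\theta_t(z),\qquad \rho_{(g,t)}(u,n)=(\tilde\alpha_g\theta_t(u),gng^{-1}).$$
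We write $\Inv(\alpha)=(C,N(\alpha),E(\alpha),\rho)$, and abbreviate $\rho_{(g,0)}$ and $\rho_{(1,t)}$ to $\rho_g$ and $\rho_t$. For trivial $\eps$ this is a way of recording the module and the characteristic invariant of \cite{KaST}.

Abstractly, a \emph{characteristic system} $(C,N,E,\rho)$ for $(G,\eps)$ consists of the following.
\begin{enumerate}
\item[(a)] A commutative von Neumann algebra $C$, with an action $\rho$ of $G\times\Rdb$ in which $\rho_{(g,t)}$ is a symmetry of sign $\eps(g)$, and $(\rho_t)$ is a continuous ergodic flow.
\item[(b)] A normal subgroup $N$ of $G$ contained in $G_+$, and a central extension $1\to U(C)\to E\to N\to1$. We write $[\xi]\in N$ for the image of $\xi\in E$.
\item[(c)] An action $\rho$ of $G\times\Rdb$ by automorphisms of $E$, extending the action on $U(C)$, such that $t\mapsto\rho_t(\xi)\xi^{-1}\in U(C)$ is continuous and
$$[\rho_{(g,t)}(\xi)]=g[\xi]g^{-1},\qquad \rho_{[\xi]}(\eta)=\xi\eta\xi^{-1},\qquad \xi,\eta\in E.$$
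\end{enumerate}
The last identity forces $N$ to act trivially on $C$. An \emph{isomorphism} between two systems with the same $N$ is a linear $*$-isomorphism $C\to C'$ together with a group isomorphism $E\to E'$ over $N$, both equivariant, which agree on $U(C)$. Clearly $\Inv(\alpha)$ is a characteristic system.

\begin{lemma}\label{invar}
If $\beta_g=\Ad w_g\circ\alpha_g$ for an $\alpha$-cocycle $w$, then $(u,n)\mapsto(w_nu,n)$ and $\id_C$ form an isomorphism $\Inv(\alpha)\to\Inv(\beta)$. Hence cocycle conjugate actions have isomorphic systems.
\end{lemma}

\begin{proof}
We have $\tilde\beta_g=\Ad w_g\circ\tilde\alpha_g$, so the groups $N$ and the actions on $C$ agree. If $(u,m),(u',n)\in E(\alpha)$ then $w_muw_nu'=w_m\alpha_m(w_n)uu'=w_{mn}uu'$. The map commutes with $\rho_t$, since $\theta_t$ fixes $w_n$. Finally, if $(u,n)\in E(\alpha)$ and $n'=gng^{-1}$, then
$$\tilde\beta_g(w_nu)=w_{gn}\tilde\alpha_g(u)w_g^*=w_{n'g}\,\alpha_{n'}(w_g^*)\,\tilde\alpha_g(u)=w_{n'}\tilde\alpha_g(u).$$
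Conjugation by $\sigma\in\Aut(M)$ gives the isomorphism of systems induced by $\tilde\sigma$.
\end{proof}

\begin{theorem}\label{class}
Let $G$ be a countable amenable group and $\eps:G\to\{\pm1\}$ a homomorphism.
\begin{enumerate}
\item Two $\eps$-actions $\alpha,\beta$ of $G$ on an injective factor, not of type {\rm I}, are cocycle conjugate if and only if $\Inv(\alpha)\cong\Inv(\beta)$.
\item Every characteristic system for $(G,\eps)$ is isomorphic to $\Inv(\alpha)$ for an $\eps$-action $\alpha$ on an injective factor of type {\rm II}$_\infty$ or {\rm III}.
\item A system arises from an $\eps$-action on $\cR$ if and only if its flow is the translation flow on $L^\infty(\Rdb)$, and $G$ fixes the real valued functions.
\end{enumerate}
\end{theorem}

Item (1) is proved in Section \ref{uniq}, and the others in Section \ref{mod}. By Theorem \ref{known} (3), the factor in (2) is determined by the flow $(C,\rho_t)$.

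\medskip

{\bf Examples.} 1)\ If $N$ is trivial then the system is just the action on $C$. In particular, for every $(G,\eps)$ there is exactly one cocycle conjugacy class of $\eps$-actions on $\cR$ in which no element other than the identity is inner.

2)\ In type III$_1$ we have $C=\Cdb$, and $\rho_t(\xi)=e^{it\nu([\xi])}\xi$ for a homomorphism $\nu:N\to\Rdb$. That $\rho_t$ commutes with $\rho_g$ means that $\nu(gng^{-1})=\eps(g)\nu(n)$. So the conjugate linear elements reverse the modular parameter.

\section{Real factors}\label{real}

By a \emph{real factor} we mean a real von Neumann algebra $A$ with center $\Rdb1$. Its complexification $M=A_c$ is a factor, and $A$ is the fixed point algebra of a conjugate linear symmetry $\kappa$ with $\kappa^2=\id$ (see \cite{ARU}). We call $A$ a \emph{real form} of $M$. We say that $A$ is injective, or of a given type, if $M$ is.

An action $\alpha$ of a group $H$ on $A$ gives an $\eps$-action $\alpha^c$ of $G=H\times\{\pm1\}$ on $M$. Here $\eps$ is the second coordinate, $H$ acts by the complexification of $\alpha$, and $s=(1,-1)$ acts as $\kappa$. Every $\eps$-action of $G$ arises in this way. Cocycle conjugacy of actions on real factors is defined using isomorphisms of the real algebras, and cocycles with values in them.

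\begin{theorem}\label{realact}
Let $\alpha$ and $\beta$ be actions of a countable amenable group $H$ on real forms $A$ and $B$ of an injective factor $M$, not of type {\rm I}. Then $\alpha$ and $\beta$ are cocycle conjugate if and only if $\Inv(\alpha^c)\cong\Inv(\beta^c)$.
\end{theorem}

\begin{proof}
A real cocycle conjugacy complexifies to one between $\alpha^c$ and $\beta^c$, with $w_s=1$. Conversely, if the systems are isomorphic then Theorem \ref{class} gives $\beta^c_g=\Ad w_g\circ\gamma_g$, where $\gamma=\sigma\alpha^c\sigma^{-1}$ and $w$ is a $\gamma$-cocycle. By Lemma \ref{elem} (1), $w_s=v\gamma_s(v^*)$ for a unitary $v$. Replacing $\sigma$ by $\Ad v\circ\sigma$, and $w_g$ by $w_g\gamma_g(v)v^*$, we may assume that $w_s=1$. Then $\sigma\alpha^c_s\sigma^{-1}=\beta^c_s$, so that $\sigma(A)=B$. For $h\in H$ we have $w_h=w_{hs}=w_{sh}=\beta^c_s(w_h)$, and so $w_h\in B$.
\end{proof}

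The range of this invariant is given by Theorem \ref{class}. Write $\Aut_\theta(C)$ for the group of automorphisms of $C$ which commute with the flow of weights. A real form $A$ determines an element $T_A$ of this group by $T_A(z)=\tilde\kappa(z^*)$.

\begin{corollary}\label{forms}
Let $M$ be an injective factor, not of type {\rm I}. Then $A\mapsto T_A$ induces a bijection from the isomorphism classes of real forms of $M$ onto the conjugacy classes of elements $T\in\Aut_\theta(C)$ with $T^2=\id$. In particular, the injective real factors of type {\rm III} are classified by the pairs consisting of an ergodic flow, other than translation on $\Rdb$, and a commuting automorphism of order at most two.
\end{corollary}

\begin{proof}
Take $H$ trivial. Then $N$ must be trivial, and a system is just an ergodic flow with a commuting conjugate linear involution $z\mapsto T(z^*)$. Apply Theorem \ref{realact} and Theorem \ref{class} (2) and (3). In type II we have $\Aut_\theta(C)\cong\Rdb$, so that $T=\id$.
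\end{proof}

\begin{corollary}
For each $n\ge1$ there is an injective factor of type {\rm III}$_0$ with exactly $n$ real forms up to isomorphism. There is also one with a continuum of real forms.
\end{corollary}

\begin{proof}
Let $K=S_{2n-1}\times\Zdb_3$, which has exactly $n$ conjugacy classes of elements with square $1$. By Greenberg \cite{Gr}, $K$ is the full group of orientation preserving isometries of some closed oriented hyperbolic surface. The horocycle flow on the unit tangent bundle of this surface is mixing, so it is the flow of weights of an injective III$_0$ factor. A nonsingular automorphism commuting with this flow preserves the invariant probability measure, by ergodicity. By Ratner's rigidity theorem \cite{Rat} it is therefore the composition of an element of the flow with a map induced by an element of $K$. So $\Aut_\theta(C)\cong\Rdb\times K$, and Corollary \ref{forms} applies.

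Next take the ergodic flow with pure point spectrum a countable subgroup $\Lambda\subset\Rdb$. Then $\Aut_\theta(C)$ is the dual group of $\Lambda$, so the real forms correspond to $\Hom(\Lambda,\{\pm1\})$. Let $\Lambda$ be free abelian of infinite rank.
\end{proof}

{\bf Remarks.} 1)\ The cases $\Lambda=0$ and $\Lambda\cong\Zdb$ of the last paragraph recover the known counts in types III$_1$ and III$_\lambda$.

2)\ On the injective real factor of type III$_1$, Theorem \ref{realact} takes a simple form. Since $s$ is central, $\nu=0$ in Example 2 above. If $\rho_s(\xi)=z\xi$ with $z\in\Tdb$, then $\rho_s$ fixes $z^{1/2}\xi$. So the fixed points of $\rho_s$ in $E$ form a central extension of $N$ by $\{\pm1\}$. This extension, with its $H$-action, determines the system and is thus a complete invariant.

\section{Cohomology in the central sequence algebra}\label{coh}

We begin with the results that we need from the linear theory.

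\begin{theorem}[Ocneanu {\cite[5.7, 7.2, 7.4, 8.3]{Oc}}]\label{ocn}
Let $M$ be a McDuff factor and $Q$ a countable amenable group. For $q\in Q$ let $\gamma_q\in\Aut(M_\omega)$ be induced by a convergent sequence in $\Aut(M)$, whose limit is not centrally trivial if $q\ne1$.
\begin{enumerate}
\item Suppose that $(\gamma,a)$ is a normalized cocycle action, so that $a(p,q)\in U(M_\omega)$, $\gamma_p\gamma_q=\Ad a(p,q)\circ\gamma_{pq}$ and $a(p,q)a(pq,r)=\gamma_p(a(q,r))a(p,qr)$. Then there are $b_q\in U(M_\omega)$ with $b_p\gamma_p(b_q)a(p,q)=b_{pq}$.
\item If $\gamma$ is an action, then every $\gamma$-cocycle has the form $v\gamma_q(v^*)$ with $v\in U(M_\omega)$, and the fixed point algebra of $\gamma$ is of type {\rm II}$_1$.
\end{enumerate}
\end{theorem}

In this section and the next, $M$ is an injective factor which is not of type I. We fix a countable group $F$, a homomorphism $\eps:F\to\{\pm1\}$, and a normal subgroup $L$ of $F$ with $L\subset F_+$ and $F/L$ amenable. Put $Q_+=F_+/L$. If $\eps$ is nontrivial we also fix $r\in F\setminus F_+$.

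Let $\alpha$ be an $\eps$-action of $F$ on $M$ with $N(\alpha)=L$. By Theorem \ref{known} (2), $\alpha$ induces an action of $Q_+$ on $M_\omega$ to which Theorem \ref{ocn} applies. Its fixed point algebra $B$ is therefore of type II$_1$. If $\eps$ is nontrivial, then all the $\alpha_f$ with $f\notin F_+$ restrict to one conjugate linear symmetry $\kappa$ of $B$, and $\kappa^2=\id$.

\begin{proposition}\label{one}
If $w:F\to U(M_\omega)$ is an $\alpha$-cocycle with $w_l=1$ for $l\in L$, then there is $v\in U(M_\omega)$ with $w_f=v\alpha_f(v^*)$ for all $f\in F$.
\end{proposition}

\begin{proof}
Since $w_{fl}=w_f$, Theorem \ref{ocn} (2) gives a unitary $v_0$ with $w_h=v_0\alpha_h(v_0^*)$ for $h\in F_+$. Replacing $w_f$ by $v_0^*w_f\alpha_f(v_0)$, we may assume that $w=1$ on $F_+$, and that $\eps$ is nontrivial. Then $w$ has a constant value $a$ on $rF_+$. For $h\in F_+$ we have $\alpha_h(a)=w_{hr}=a$, so $a\in B$. Also $a\kappa(a)=w_{r^2}=1$. Now apply Lemma \ref{elem} (1) in $B$.
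\end{proof}

\begin{proposition}\label{two}
Let $\alpha^k$ be cocycle perturbations of $\alpha$ which converge pointwise to an $\eps$-action $\beta$ with $N(\beta)=L$. Let $\gamma_f$ be the symmetry of $M_\omega$ induced by $(\alpha^k_f)$. Suppose that $d:L\to U(M_\omega)$ is a homomorphism with
\begin{equation}\label{tw}
\gamma_l=\Ad d_l,\qquad \gamma_f(d_l)=d_{flf^{-1}},\qquad f\in F,\ l\in L.
\end{equation}
Then there is a $\gamma$-cocycle $z:F\to U(M_\omega)$ with $z_l=d_l^*$ for $l\in L$.
\end{proposition}

\begin{proof}
We first find such a cocycle on $F_+$. Choose a section $q\mapsto\hat q$ of $F_+\to Q_+$ with $\hat1=1$, and put $m(p,q)=\hat p\,\hat q\,(\widehat{pq})^{-1}\in L$. By (\ref{tw}), the $\gamma_{\hat q}$ and $a(p,q)=d_{m(p,q)}$ form a cocycle action of $Q_+$. For $q\ne1$ the limit $\beta_{\hat q}$ is not centrally trivial. Take $b_q$ as in Theorem \ref{ocn} (1), note that $b_1=1$, and define $y_{l\hat q}=b_qd_l^*$ for $l\in L$. If $f=l\hat p$ and $f'=l'\hat q$, then $ff'=l''\,\widehat{pq}$ with $l''=l\,(\hat pl'\hat p^{-1})\,m(p,q)$. Hence
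$$y_f\gamma_f(y_{f'})=b_p\gamma_{\hat p}(b_q)\,d_{\hat pl'\hat p^{-1}}^*\,d_l^*=b_{pq}\,d_{l''}^*=y_{ff'}.$$
So $y$ is a cocycle on $F_+$ with $y_l=d_l^*$. We may now assume that $\eps$ is nontrivial.

For a projection $e$ write $e^+=e$ and $e^-=1-e$. Claim: there is a projection $e\in M_\omega$ which commutes with every $y_h$, and satisfies $\gamma_f(e)=e^{\eps(f)}$ for all $f\in F$.

By Lemma \ref{elem} (2) there is a projection $p\in B$ with $\kappa(p)=1-p$. Lift $p$ to a sequence of projections and pass to a subsequence. We obtain projections $p_j\in M$ such that, as $j\to\infty$, we have $\|[p_j,\varphi]\|\to0$ for $\varphi\in M_*$, and $\alpha_f(p_j)-p_j^{\eps(f)}\to0$ strong* for $f\in F$. Such a sequence asymptotically commutes strong* with each element of $M$. Let $(y_h^k)_k$ represent $y_h$. Since $\alpha^k_f$ is an inner perturbation of $\alpha_f$, for each fixed $k$, $f$ and $h$ we have
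$$\alpha_f^k(p_j)-p_j^{\eps(f)}\to0,\qquad [y_h^k,p_j]\to0$$
strong* as $j\to\infty$. Fix a norm defining the strong* topology on bounded sets, and enumerate $F$ and $F_+$. Choose $j(k)\ge k$ so that at $j=j(k)$ these elements have norm less than $1/k$ for the first $k$ values of $f$ and of $h$. Then $e=(p_{j(k)})_k$ proves the Claim.

We now induce $y$ to $F$, as in Shapiro's lemma. Put $r_+=1$ and $r_-=r$. For $f\in F$ and a sign $x$ put $h(f,x)=r_x^{-1}fr_{\eps(f)x}\in F_+$, and define
$$z_f=\sum_{x=\pm}\gamma_{r_x}\big(y_{h(f,x)}\,e\big).$$
The summand indexed by $x$ is a unitary in $e^xM_\omega e^x$, so $z_f$ is unitary. Since $fr_{\eps(f)x}=r_xh(f,x)$, we have
$$z_f\gamma_f(z_{f'})=\sum_{x=\pm}\gamma_{r_x}\Big(y_{h(f,x)}\,\gamma_{h(f,x)}\big(y_{h(f',\eps(f)x)}\big)\,e\Big).$$
This is $z_{ff'}$, because $h(f,x)h(f',\eps(f)x)=h(ff',x)$. Finally, for $l\in L$ we have $z_l=\sum_x\gamma_{r_x}(d_{r_x^{-1}lr_x}^*)\,e^x=d_l^*$, by (\ref{tw}).
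\end{proof}

\section{Uniqueness}\label{uniq}

We keep the notation of Section \ref{coh}, and suppose in addition that $F$ is the free group on a set $S$. A \emph{marked action} is a pair $x=(\alpha,u)$, where $\alpha$ is an $\eps$-action of $F$ on $M$ with $N(\alpha)=L$, and $u:L\to U(\tM)$ is a homomorphism with $\tilde\alpha_l=\Ad u_l$. Its \emph{type} consists of the restrictions $\tilde\alpha_f|_C$, and the elements $\lambda(f,t,l)\in U(C)$ defined by
\begin{equation}\label{type}
\tilde\alpha_f\theta_t(u_{f^{-1}lf})=\lambda(f,t,l)\,u_l,\qquad f\in F,\ t\in\Rdb,\ l\in L.
\end{equation}
Let $\cX$ be the set of all marked actions of one fixed type. It is a metrizable space, being a subspace of $\Sym(M)^F\times U(\tM)^L$.

Since $F$ is free, each $w\in W=U(M)^S$ extends uniquely to an $\alpha$-cocycle $(w_f)_{f\in F}$. For such $w$, and for $\sigma\in\overline{\Int}(M)$, define
$$w\cdot(\alpha,u)=(\Ad w_f\circ\alpha_f,\ w_lu_l),\qquad \sigma\cdot(\alpha,u)=(\sigma\alpha_f\sigma^{-1},\ \tilde\sigma(u_l)).$$
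Both operations preserve the type, by Lemma \ref{invar} and because $\tilde\sigma|_C=\id$. By uniqueness of the extension to a cocycle we have $w'\cdot(w\cdot x)=(w'w)\cdot x$ and $\sigma\cdot(w\cdot x)=\sigma(w)\cdot(\sigma\cdot x)$. So the Polish group $\Gamma=W\rtimes\overline{\Int}(M)$ acts on $\cX$. The action is continuous, since each $w_f$ is a fixed word in elements $\alpha_h(w_s)^{\pm1}$, and $\sigma\mapsto\tilde\sigma$ is continuous.

\begin{theorem}\label{trans}
The action of $\Gamma$ on $\cX$ is transitive.
\end{theorem}

This will follow from two lemmas.

\begin{lemma}\label{dense}
Every $W$-orbit is dense in $\cX$.
\end{lemma}

\begin{proof}
Let $x=(\alpha,u)$ and $x'=(\beta,u')$ be in $\cX$. For $s\in S$ the symmetry $\beta_s\alpha_s^{-1}$ is linear, and its extension is trivial on $C$. By Theorem \ref{known} (1) there are $w^k\in W$ with $\Ad w^k_s\circ\alpha_s\to\beta_s$ for all $s$. Put $(\alpha^k,u^k)=w^k\cdot x$. Then $\alpha^k_f\to\beta_f$ for all $f\in F$. Let $\gamma$ be the induced $\eps$-action on $M_\omega$.

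Put $d^k_l=u^k_l(u'_l)^*$. By (\ref{type}) with $f=1$, this unitary is fixed by $\theta$, and so lies in $M$. Since $\Ad d_l^k=\alpha_l^k\beta_l^{-1}\to\id$, the sequence $(d^k_l)_k$ defines $d_l\in U(M_\omega)$. We have
$$d^k_{lm}=d^k_l\,\beta_l(d^k_m),\qquad \alpha^k_l=\Ad d^k_l\circ\beta_l,\qquad l,m\in L,$$
and $\beta_l$ is centrally trivial. Hence $d$ is a homomorphism and $\gamma_l=\Ad d_l$. For $f\in F$, $l\in L$ and $m=flf^{-1}$, equation (\ref{type}) gives
$$\alpha^k_f(d^k_l)=\lambda(f,0,m)\,u^k_m\,\tilde\alpha^k_f(u'_l)^*=d^k_m\;\tilde\beta_f(u'_l)\,\tilde\alpha^k_f(u'_l)^*.$$
The unitaries $\tilde\beta_f(u'_l)\tilde\alpha^k_f(u'_l)^*$ therefore lie in $M$. They tend to $1$, by continuity of the extension to the core. So $\gamma_f(d_l)=d_m$, and (\ref{tw}) holds.

Let $z$ be given by Proposition \ref{two}. For $s\in S$ lift $z_s$ to a sequence of unitaries $(z^k_s)_k$, and extend $z^k\in W$ to an $\alpha^k$-cocycle. By induction on the length of $f$, the sequence $(z^k_f)_k$ represents $z_f$. Thus along $\omega$ we have $\Ad z^k_f\to\id$ and $z^k_ld^k_l\to1$. It follows that
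$$(z^kw^k)\cdot x=(\Ad z_f^k\circ\alpha_f^k,\ z^k_ld^k_lu'_l)\longrightarrow x'$$
along $\omega$.
\end{proof}

\begin{lemma}\label{local}
If $x\in\cX$ and $V$ is a neighborhood of $1$ in $\Gamma$, then $\overline{V\cdot x}$ is a neighborhood of $x$.
\end{lemma}

\begin{proof}
By Lemma \ref{dense} it suffices to find an open set $O\ni x$ with $O\cap(W\cdot x)\subset V\cdot x$. If there is none, then there are $w^k\in W$ with $w^k\cdot x\to x$ and $w^k\cdot x\notin V\cdot x$. Write $x=(\alpha,u)$. Then $\Ad w^k_f\to\id$ for $f\in F$, and $w^k_l\to1$ for $l\in L$. So the sequences $(w^k_f)_k$ define an $\alpha$-cocycle in $M_\omega$ which is trivial on $L$. By Proposition \ref{one} there are unitaries $v_k\in M$ such that, along $\omega$,
$$\sigma_k=\Ad v_k\to\id,\qquad c^k_f=v_k^*w^k_f\alpha_f(v_k)\to1.$$
Each $c^k$ is an $\alpha$-cocycle, and we identify it with its restriction to $S$. We have
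$$\sigma_k\circ\Ad c^k_f\circ\alpha_f\circ\sigma_k^{-1}=\Ad w^k_f\circ\alpha_f,\qquad v_kc^k_lu_lv_k^*=v_kc^k_l\alpha_l(v_k^*)u_l=w^k_lu_l.$$
That is, $w^k\cdot x=\sigma_k\cdot(c^k\cdot x)$. Since $\sigma_kc^k\to1$ in $\Gamma$ along $\omega$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{trans}}]
We follow the argument of Effros. Fix $x,x'\in\cX$ and a complete metric on $\Gamma$. Call two open sets $U,V\subset\Gamma$ \emph{linked} if the interiors of $\overline{U\cdot x}$ and $\overline{V\cdot x'}$ meet. By Lemma \ref{dense}, $\Gamma$ is linked to itself. If $U,V$ are linked, then the intersection of these interiors contains $g\cdot x$ for some $g\in U$. By Lemma \ref{local} applied at $g\cdot x$, the sets $U',V$ are linked for every open $U'\ni g$. We may shrink $V$ in the same way.

Hence there are linked pairs $U_n,V_n$ with diameters tending to $0$, and with $\overline{U_{n+1}}\subset U_n$ and $\overline{V_{n+1}}\subset V_n$. They shrink to points $g,h\in\Gamma$. If $g\cdot x\ne h\cdot x'$, then these points have disjoint closed neighborhoods, which for large $n$ contain $U_n\cdot x$ and $V_n\cdot x'$ respectively. This is impossible, so $x'=h^{-1}g\cdot x$.
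\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{class} (1)}]
One direction is Lemma \ref{invar}. For the other, let $\Phi:\Inv(\alpha)\to\Inv(\beta)$ be an isomorphism. We may assume that $\Phi|_C=\id$. Indeed if $M$ is infinite then $\Phi|_C$ is induced by an automorphism of $M$, by Theorem \ref{known} (3), and we conjugate $\alpha$ by it. If $M=\cR$ then $\Phi|_C$ commutes with translations on $L^\infty(\Rdb)$, so equals $\theta_t$ for some $t$. We then compose $\Phi$ with the automorphism $\rho_{-t}$ of $\Inv(\beta)$.

Let $\pi:F\to G$ be a surjection from a countable free group, and put $L=\pi^{-1}(N(\alpha))$. Since $L$ is free, there is a homomorphism $L\to E(\alpha)$ of the form $l\mapsto(u_l,\pi(l))$. Write $\Phi(u_l,\pi(l))=(u'_l,\pi(l))$. Then $(\alpha\circ\pi,u)$ and $(\beta\circ\pi,u')$ are marked actions for $\eps\circ\pi$. They have the same type, because $\Phi$ is equivariant and is the identity on $C$. By Theorem \ref{trans} there are $\sigma\in\overline{\Int}(M)$ and a cocycle $w$ for the action $f\mapsto\sigma\alpha_{\pi(f)}\sigma^{-1}$ such that
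$$\beta_{\pi(f)}=\Ad w_f\circ\sigma\alpha_{\pi(f)}\sigma^{-1},\qquad u'_l=w_l\,\tilde\sigma(u_l).$$
If $l\in\ker\pi$ then $u_l\in C$. So $u'_l=u_l=\tilde\sigma(u_l)$, and $w_l=1$. Thus $w$ descends to a cocycle on $G$.
\end{proof}

{\bf Remark.} This proof uses only that $G/N(\alpha)$ is amenable. It also shows that if the systems are isomorphic by a map which is the identity on $C$, then the conjugating automorphism may be chosen approximately inner.

\section{Model actions}\label{mod}

Let $G$ be a countable amenable group. Let $P\cong\cR$ be the tracial tensor product of copies of $M_2(\Cdb)$ indexed by $G\times\Ndb$. Let $b_g$ be the shift by $g$ on $P$, followed by entrywise conjugation if $\eps(g)=-1$. This is an $\eps$-action. For $1\ne g\in G_+$ the automorphism $b_g$ is outer, since it moves the central sequence given by a fixed nonscalar matrix in position $(1,j)$.

We also need an Araki--Woods factor $M_1$ of type III$_1$, built from matrix algebras with diagonal density matrices. Entrywise conjugation gives a conjugate linear involution of $M_1$. Let $(D,\delta,\tau_D)$ be the core of $M_1$, and $\kappa$ the extension of this involution. Then $D$ is an injective II$_\infty$ factor, and $\kappa$ commutes with $\delta$ and preserves $\tau_D$.

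\begin{proof}[Proof of Theorem {\rm\ref{class} (2)}]
Let $(C,N,E,\rho)$ be a characteristic system, and write $C=L^\infty(\Omega,\mu)$ with $\mu$ a probability measure. We will construct the core of the required factor. For a real measurable function $h$ on $\Omega$, let $\delta_h$ be the automorphism of $C\bar\otimes D=L^\infty(\Omega,D)$ which acts as $\delta_{h(x)}$ in the fiber at $x$. For $a=(g,t)\in G\times\Rdb$ put
$$h_a=t-\log\frac{d(\mu\circ\rho_a^{-1})}{d\mu},$$
where $\mu\circ\rho_a^{-1}$ is defined by its values on positive functions. By the chain rule, $h_{aa'}=h_a+\rho_a(h_{a'})$. Let $\kappa_g$ be $\id$ or $\kappa$ according as $\eps(g)$ is $1$ or $-1$. On $A=C\bar\otimes D\bar\otimes P$ define
$$\beta_a=(\delta_{h_a}\otimes\id)\circ(\rho_a\otimes\kappa_g\otimes b_g).$$
The three maps in the last tensor product have the same sign, so this makes sense. Since $\kappa$ commutes with $\delta$, $\beta$ is an action of $G\times\Rdb$. It is continuous in $t$, because $h_{(1,t)}\to0$ in measure as $t\to0$. By the choice of $h_a$, the map $\beta_{(g,t)}$ scales the product trace $\Tr_A$ by $e^{-t}$. For $n\in N$ we have $\beta_n=\id\otimes\id\otimes b_n$.

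Let $K$ be the crossed product of $A$ by $\beta|_N$, twisted by the $U(C)$-valued cocycle of the extension $E$. Thus $K$ is generated by $A$ and unitaries $U_\xi$, $\xi\in E$, with
$$U_\xi U_\eta=U_{\xi\eta},\qquad U_z=z\quad(z\in U(C)),\qquad U_\xi yU_\xi^*=\beta_{[\xi]}(y)\quad(y\in A).$$
There is a faithful normal expectation $\Edb:K\to A$ which kills $U_\xi$ if $[\xi]\ne1$. The weight $\Tr=\Tr_A\circ\Edb$ is a semifinite trace. The algebra $K$ is injective, since $N$ is amenable. It is of type II, being the tensor product of $D$ with a finite algebra.

The assignments $y\mapsto\beta_a(y)$ and $U_\xi\mapsto U_{\rho_a(\xi)}$ respect these relations and commute with $\Edb$. So they extend to an action $\Theta$ of $G\times\Rdb$ on $K$ by symmetries, and $\Theta_{(g,t)}$ scales $\Tr$ by $e^{-t}$. The flow $\theta_t=\Theta_{(1,t)}$ is continuous. To see this, test on the functionals $y\mapsto\varphi(\Edb(yU_\xi))$ for $\varphi\in A_*$, which are total in $K_*$, and use the continuity in (c). The last identity in (c) shows that $\Theta_{[\xi]}=\Ad U_\xi$.

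Suppose that $g\in G_+$ and $y\in K$ satisfy $yx=b_g(x)y$ for all $x\in P$. The Fourier coefficient $y_\xi=\Edb(yU_\xi^*)$ then satisfies $y_\xi b_{[\xi]}(x)=b_g(x)y_\xi$. If $y_\xi\ne0$, then slicing by a suitable normal functional on $C\bar\otimes D$ gives a nonzero element of $P$ with the same property. Hence $b_{g[\xi]^{-1}}$ is inner, and $g=[\xi]$. Taking $g=1$ we see that $Z(K)\subset A$, and so $Z(K)=C$. It also follows that $\Theta_g$ is inner only if $g\in N$.

As recalled in the introduction, $(K,\theta,\Tr)$ is the core of $M=K^\theta$. Since the flow on $C$ is ergodic, $M$ is a factor. It is injective and not of type I, because its core is injective and of type II. It is infinite, since it contains $1\otimes M_1\otimes1$. Let $\alpha_g$ be the restriction of $\Theta_g$ to $M$. Then $\tilde\alpha_g=\Theta_g$, since $\Theta_g$ commutes with $\theta$ and preserves $\Tr$. Therefore $N(\alpha)=N$, and $\xi\mapsto(U_\xi,[\xi])$ gives an isomorphism of our system with $\Inv(\alpha)$.
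\end{proof}

The finite case is simpler.

\begin{proposition}\label{finite}
Let $N\subset G_+$ be normal in $G$, and let $E_0$ be a central extension of $N$ by $\Tdb$. Suppose that $G$ acts on $E_0$ by automorphisms $\rho_g$, with $\rho_g(z)=z^{\eps(g)}$ for $z\in\Tdb$, $[\rho_g(\xi)]=g[\xi]g^{-1}$, and $\rho_{[\xi]}(\eta)=\xi\eta\xi^{-1}$. Then there are an $\eps$-action $\alpha$ on $\cR$ with $N(\alpha)=N$, and a homomorphism $U:E_0\to U(\cR)$, such that
$$U_z=z\quad(z\in\Tdb),\qquad \alpha_{[\xi]}=\Ad U_\xi,\qquad \alpha_g(U_\xi)=U_{\rho_g(\xi)}.$$
\end{proposition}

\begin{proof}
Repeat the construction of $K$ and $\Theta$ with $A=P$, $\beta=b$ and $E=E_0$, omitting the flow. The argument with Fourier coefficients shows that $K$ is a factor, and that $\Theta_g$ is inner exactly for $g\in N$. Since $K$ is finite, injective and infinite dimensional, $K\cong\cR$ by \cite{Co2}. The core of $\cR$ is $\cR\bar\otimes L^\infty(\Rdb)$, so an automorphism of $\cR$ is inner exactly when its extension is.
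\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{class} (3)}]
On $\cR\bar\otimes L^\infty(\Rdb)$ the flow $\theta$ is translation. A symmetry of $\cR$ preserves the trace, so its extension fixes the real functions in $L^\infty(\Rdb)$. Thus the conditions are necessary.

Conversely, suppose that they hold, and let $E_0$ be the group of points of $E$ fixed by the flow. Every continuous $U(C)$-valued cocycle for the translation flow is a coboundary. Applied to $t\mapsto\rho_t(\xi)\xi^{-1}$, this shows that $E_0$ meets every coset of $U(C)$. Also $E_0\cap U(C)=\Tdb$, and $E_0$ is $G$-invariant. Take $\alpha$ and $U$ as in Proposition \ref{finite}. Then $z\xi\mapsto(U_\xi\otimes z,[\xi])$, for $z\in U(C)$ and $\xi\in E_0$, gives an isomorphism of the system with $\Inv(\alpha)$.
\end{proof}

\section{Outer symmetries}\label{outer}

Theorem \ref{trans} does not require the action of $F$ to factor through an amenable group. So it also applies to actions which are defined only modulo inner automorphisms. Let $Q$ be a countable amenable group with a homomorphism $\eps:Q\to\{\pm1\}$. An \emph{$\eps$-kernel} on $\cR$ is an injective homomorphism $Q\to\Sym(\cR)/\Int(\cR)$ with sign $\eps$. Write $\Tdb_\eps$ for the circle with the action $q\cdot z=z^{\eps(q)}$.

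Fix a presentation $Q=F/L$ with $F$ countable and free. The group $\Hom(L,\Tdb)$ is a $Q$-module, with $(f\cdot\chi)(l)=\chi(f^{-1}lf)^{\eps(f)}$. The reduction theorem of Eilenberg and MacLane \cite{EM} gives
$$H^1(Q,\Hom(L,\Tdb))\cong H^3(Q,\Tdb_\eps).$$
Given an $\eps$-kernel, lift it to an $\eps$-action $\alpha$ of $F$. As $L$ is free, there is a homomorphism $u:L\to U(\cR)$ with $\alpha_l=\Ad u_l$. Define $\lambda_f\in\Hom(L,\Tdb)$ by $\alpha_f(u_{f^{-1}lf})=\lambda_f(l)u_l$. Then $\lambda_{ff'}=\lambda_f\,(f\cdot\lambda_{f'})$, and $\lambda_l=1$ for $l\in L$. So $\lambda$ is a $1$-cocycle on $Q$.

The other choices of $u$ are the $\chi u$ with $\chi\in\Hom(L,\Tdb)$, and these change $\lambda$ by an arbitrary coboundary. Another lift of the kernel is a cocycle perturbation of $\alpha$, since $F$ is free, and so yields the same class by Lemma \ref{invar}. We call the resulting element of $H^3(Q,\Tdb_\eps)$ the \emph{obstruction}. For trivial $\eps$ the next result is due to Jones and Ocneanu \cite{J1,J2,Oc}, and the passage to $F/[L,L]$ in its proof follows Jones.

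\begin{theorem}
The obstruction is a bijection from the $\eps$-kernels of $Q$ on $\cR$, up to conjugacy by $\Aut(\cR)$, onto $H^3(Q,\Tdb_\eps)$.
\end{theorem}

\begin{proof}
Conjugate kernels clearly have the same obstruction. If two kernels have the same obstruction, then we may choose $(\alpha,u)$ and $(\beta,u')$ for them with the same $\lambda$. These are marked actions of the same type. By Theorem \ref{trans} there is $\sigma\in\Aut(\cR)$ such that $\beta_f$ and $\sigma\alpha_f\sigma^{-1}$ agree modulo $\Int(\cR)$ for every $f$.

Now let a cocycle $\lambda$ be given. Put $G=F/[L,L]$ and $N=L/[L,L]$. Then $N$ is abelian and $G/N=Q$, so $G$ is amenable. On $E_0=\Tdb\times N$ define
$$\rho_g(z,n)=\big(z^{\eps(g)}\lambda_g(gng^{-1}),\ gng^{-1}\big).$$
The cocycle identity says that this is an action. The subgroup $N$ acts trivially and $E_0$ is abelian, so Proposition \ref{finite} applies. The resulting action of $G$ induces an $\eps$-kernel of $Q$. Taking $u_l=U_{(1,\,l[L,L])}$, we find that $\alpha_f(u_{f^{-1}lf})=\lambda_f(l)u_l$, as required.
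\end{proof}

\end{document}
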